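\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\m}{\mathbf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Semialgebraic graphs attain the off-diagonal Ramsey exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
A graph is \emph{semialgebraic} if its vertices are points of $\R^d$ and adjacency is decided by the signs of a bounded number of polynomials of bounded degree. Tomon proved that if the polynomials are linear, then such a graph with no clique of size $s$ and no independent set of size $n$ has at most $n^{1+o(1)}$ vertices. We show that without linearity, no exponent below the Erd\H{o}s--Szekeres exponent $s-1$ is valid. For every $s\geq 3$ and $\eps>0$, there are semialgebraic graphs of complexity $O_{s,\eps}(1)$ on $n^{s-1-\eps}$ vertices with no clique of size $s$ and no independent set of size $n$. For $s=3$, this improves the bound $n^{4/3}$ of Suk and Tomon to $n^{2-\eps}$. The graphs can be defined by one bilinear inequality, and they are intersection graphs of simplices in bounded dimension. We also determine the exponent up to an absolute constant factor for every $s$ and $d$.

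The main step is a transference theorem: a graph defined by polynomial equations over a large prime field has a spanning subgraph which is semialgebraic over the reals and has almost the same independence number.
\end{abstract}

\section{Introduction}

The Ramsey number $R(s,n)$ is the least $N$ for which every $N$-vertex graph has a clique of size $s$ or an independent set of size $n$. Erd\H{o}s and Szekeres \cite{ESz35} showed in 1935 that $R(s,n)\leq n^{s-1}$. For fixed $s$, this is now known to be sharp up to polylogarithmic factors. The case $s=3$ is due to Erd\H{o}s \cite{E61}, the case $s=4$ to Mattheus and Verstraete \cite{MV24}, and the general case to Brada\v{c} \cite{B26}. The first of these constructions is random, and the other two combine randomness with geometry over finite fields.

Graphs coming from \emph{real} geometry tend to be much worse Ramsey graphs. They are usually studied in the following framework. A graph $G$ is \emph{semialgebraic of complexity $t$} if $V(G)\subset\R^d$ for some $d\leq t$, and there are $t$ polynomials $f_1,\dots,f_t:\R^d\times\R^d\to\R$ of degree at most $t$ such that the signs of $f_1(\m{x},\m{y}),\dots,f_t(\m{x},\m{y})$ determine whether two distinct vertices $\m{x},\m{y}$ are adjacent. We call $d$ the \emph{dimension}, and we do not distinguish between isomorphic graphs. When the polynomials are linear, $G$ is \emph{semilinear}, a notion due to Basit, Chernikov, Starchenko, Tao and Tran \cite{BCSTT}.

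In the symmetric case $s=n$, the effect of geometry is drastic. Alon, Pach, Pinchasi, Radoi\v{c}i\'c and Sharir \cite{APPRS} proved that the Ramsey numbers of semialgebraic graphs of bounded complexity are polynomial in $n$, whereas $R(n,n)$ is exponential. This paper is about the effect of geometry when $s$ is fixed.

\subsection{Asymmetric Ramsey properties of semialgebraic graphs}

Write $S_t(s,n)$ for the least $N$ such that every $N$-vertex semialgebraic graph of complexity $t$ has a clique of size $s$ or an independent set of size $n$. Tomon \cite{T23} proved that the corresponding quantity for semilinear graphs is at most $O_{s,t}(n)\cdot(\log n)^{O_t(1)}$. This explains the almost linear Ramsey numbers of intersection graphs of boxes, shift graphs, and many other families. Some assumption like linearity is needed here, since Suk and Tomon \cite{ST21} used point-line incidences to show that $S_t(3,n)=\Omega(n^{4/3})$ for some $t$. We know of no better bound for $s=3$ in the literature.

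This leaves open whether all semialgebraic graphs obey a bound with a smaller exponent than that of Erd\H{o}s and Szekeres. Our main result is that they do not, for any $s$.

\begin{theorem}\label{thm:main}
For every integer $s\geq 3$ and every $\eps>0$ there exists $t$ such that, for all sufficiently large $n$,
$$n^{s-1-\eps}\leq S_t(s,n)\leq n^{s-1}.$$
\end{theorem}

We deduce this from a more precise statement, which keeps track of the dimension. As usual, $\alpha(G)$ is the independence number of $G$.

\begin{theorem}\label{thm:dim}
There is an absolute constant $C$ with the following property. Let $s\geq 3$ and $d\geq 1$ be integers, and let $N$ be sufficiently large in terms of $s$ and $d$. Then there is a $K_s$-free semialgebraic graph $G$ of dimension $d$ and complexity $4d$ on $N$ vertices such that
$$\alpha(G)\leq N^{\frac{1}{s-1}+\frac{C}{d}}.$$
\end{theorem}

Both terms in the exponent are needed. The first is forced by the Erd\H{o}s--Szekeres bound. The second is forced by the next theorem, which is a short consequence of a regularity lemma of Tidor and Yu \cite{TY}.

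\begin{theorem}\label{thm:upper}
For all positive integers $d,t$, every $s\geq 2$ and every $0<\gamma<1/d$, there exists $c>0$ such that every $K_s$-free semialgebraic graph $G$ of dimension $d$ and complexity $t$ on $N$ vertices satisfies $\alpha(G)\geq cN^{\gamma}$.
\end{theorem}

Thus the best exponent of $n$ that is valid for all $K_s$-free semialgebraic graphs in $\R^d$ is $\Theta(\min\{s,d\})$, with absolute implied constants. For fixed $s$, it is $s-1-O_s(1/d)$.

\subsection{From finite fields to the reals}

Let $p$ be a prime. Call a graph $G$ on vertex set $[N]=\{1,\dots,N\}$ \emph{$(p,r,h)$-modular} if there are matrices $A_1,\dots,A_h\in\F_p^{N\times N}$ of rank at most $r$ such that, for $x<y$, the set $\{j:A_j(x,y)=0\}$ determines whether $xy$ is an edge. Evaluating a polynomial $f(\m{x},\m{y})$ with $r$ monomials on pairs of points gives a matrix of rank at most $r$. So this notion includes the algebraic graphs of bounded complexity over $\F_p$ studied in \cite{SuT22}. It also includes the graphs of Brada\v{c}.

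The principal new ingredient of the paper is that every modular graph can be thinned out to a real semialgebraic graph at little cost to its independence number.

\begin{theorem}\label{thm:transfer}
Let $r,h$ and $k\geq 8$ be positive integers, and let $p$ be a prime that is sufficiently large in terms of $r,h,k$. Every $(p,r,h)$-modular graph $G$ on at most $p^r$ vertices has a spanning subgraph $G'$ that is semialgebraic of dimension $1+10hrk$ and complexity $1+32hrk$, and satisfies
$$\alpha(G')\leq p^{15h/k}\,\alpha(G).$$
\end{theorem}

Here is the idea. Divisibility of an integer $F$ by $p$ becomes a real equation once the quotient $F/p$ is known. By expanding in base $p^{1/k}$, we arrange that all relevant quotients have size $O(p^{1/k})$. Fixing the most popular quotient would keep many edges, but it would give no control over independent sets. Instead, we let the two ends of each edge guess the quotient together. Every vertex receives a constant number of random points of a small planar grid, and the guesses are the slopes of the lines joining corresponding points. Whether a guess is accurate can be checked by polynomial inequalities. We show that every large set of vertices spans an edge with an accurate guess. This uses a theorem of Cohen, Pohoata and Zakharov \cite{CPZ} from their work on Heilbronn's triangle problem.

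\subsection{Simplices and hypergraphs}

A $K_s$-free intersection graph of $N$ axis-parallel boxes in fixed dimension has chromatic number $(\log N)^{O(1)}$, see \cite{T23}, and see \cite{T26} for recent lower bounds. Polynomial growth is possible for objects in arbitrary directions: Tomon \cite{T24} found triangle-free intersection graphs of lines in $\R^3$ with chromatic number $\Omega(N^{1/15})$. Our graphs also have simple geometric descriptions.

\begin{theorem}\label{thm:simplices}
For every $s\geq 3$ and $\eps>0$ there exists $D$ such that, for all sufficiently large $N$, there is a $K_s$-free graph $G$ on $[N]$ with $\alpha(G)\leq N^{1/(s-1)+\eps}$ and the following properties.
\begin{description}
\item[(i)] There is a real symmetric matrix $Q$ of rank at most $D$ such that, for $x\neq y$, the entry $Q(x,y)$ is positive if $xy$ is an edge and negative otherwise.
\item[(ii)] $G$ is the intersection graph of $N$ simplices in $\R^D$.
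\end{description}
\end{theorem}

By (i), the jump from exponent $1$ to exponent $s-1$ already happens when linear inequalities are replaced by a single bilinear one. By (ii), $K_s$-free intersection graphs of simplices can have chromatic number $N^{1-1/(s-1)-\eps}$. This is optimal up to $\eps$, as every $K_s$-free graph can be colored with $O_s(N^{1-1/(s-1)})$ colors by repeatedly removing a largest independent set.

Finally, let $S^{3}_t(s,n)$ be the analogue of $S_t(s,n)$ for 3-uniform semialgebraic hypergraphs. Conlon, Fox, Pach, Sudakov and Suk \cite{CFPSS} conjectured that it is polynomial in $n$ for fixed $s$ and $t$. Jin and Tomon \cite{JT} refuted this by proving $S^3_t(4,n)\geq 2^{(\log n)^{4/3-o(1)}}$ for some $t$. Inserting our graphs in their argument gives the following.

\begin{theorem}\label{thm:hyper}
For every $s\geq 4$ and $\eps>0$ there exists $t$ such that $S^3_t(s,n)\geq 2^{(\log n)^{s-2-\eps}}$ for all sufficiently large $n$.
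\end{theorem}

\medskip

Section \ref{sect:prelim} contains two preliminary facts. Theorem \ref{thm:transfer} is proved in Section \ref{sect:transfer}, and Theorem \ref{thm:upper} in Section \ref{sect:upper}. The constructions behind Theorems \ref{thm:main}, \ref{thm:dim}, \ref{thm:simplices} and \ref{thm:hyper} are given in Section \ref{sect:construction}. We end with a few open questions. Logarithms are natural.

\section{Preliminaries}\label{sect:prelim}

Cohen, Pohoata and Zakharov \cite{CPZ} proved the following with any exponent smaller than $2/3$ in place of $5/8$. For us, it only matters that the exponent exceeds $1/2$.

\begin{lemma}[\cite{CPZ}]\label{lemma:CPZ}
There is a constant $C_0$ such that the following holds for every $n\geq 2$. If $q_1,\dots,q_n\in[0,1]^2$, and $\ell_i$ is a line through $q_i$ for each $i\in[n]$, then there exist $i\neq j$ such that the distance from $q_j$ to $\ell_i$ is at most $C_0n^{-5/8}$.
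\end{lemma}

The next lemma lifts a low-rank matrix over $\F_p$ to a low-rank real matrix with small entries. The digit expansion in its proof is a standard device in lattice cryptography, see for example \cite{BGV}.

\begin{lemma}\label{lemma:digits}
Let $A\in\F_p^{N\times N}$ have rank at most $r$, let $k$ be a positive integer, and put $M=rk\lceil p^{1/k}\rceil$. There are vectors $X(x),Y(x)\in\R^{rk}$ for $x\in[N]$ such that $\theta(x,y)=\langle X(x),Y(y)\rangle$ lies in $[0,M]$, and $p\,\theta(x,y)$ is an integer congruent to $A(x,y)$ modulo $p$, for all $x,y\in[N]$.
\end{lemma}

\begin{proof}
Write $A(x,y)\equiv\sum_{i=1}^ra_i(x)b_i(y)$ with $a_i(x),b_i(y)\in\{0,\dots,p-1\}$. Let $B=\lceil p^{1/k}\rceil$, and expand $a_i(x)=\sum_{j=0}^{k-1}X_{ij}(x)B^j$ with digits $0\leq X_{ij}(x)<B$. Let $Y_{ij}(y)$ be the fractional part of $B^jb_i(y)/p$. Each of the $rk$ terms of $\theta(x,y)=\sum_{i,j}X_{ij}(x)Y_{ij}(y)$ lies in $[0,B]$. Also, $pY_{ij}(y)$ is an integer congruent to $B^jb_i(y)$, which gives the second claim.
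\end{proof}

\section{Sparsifying modular graphs}\label{sect:transfer}

The goal of this section is Theorem \ref{thm:transfer}. Given a positive integer $M$, set
$$L=M^7\qquad\text{and}\qquad Z=[L]^2.$$
For $z\in Z$ and $\theta\in[0,M]$, define the \emph{strip}
$$\tau(z,\theta)=\{z+(v,u)\in Z:\ v\neq 0\text{ and }|v\theta-u|<1\}.$$
It consists of the grid points other than $z$ that are close to the line of slope $\theta$ through $z$. Each value of $v$ allows at most two values of $u$, so $|\tau(z,\theta)|\leq 2L$. For a positive integer $T$ and $\m{z}\in Z^T$, let
$$\Omega(\m{z},\theta)=\{\m{w}\in Z^T:\ \m{w}(i)\in\tau(\m{z}(i),\theta)\text{ for an odd number of indices }i\in[T]\}.$$
We ask for an odd number of indices, rather than at least one, because this will let us merge several inequalities into one in Theorem \ref{thm:simplices}.

The following statement is the core of the proof. It applies to an arbitrary graph with arbitrary edge labels.

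\begin{theorem}\label{thm:guess}
There exists $M_0$ such that the following holds for all positive integers $M\geq M_0$, $T\leq M$ and $N\leq M^{T/4}/2$. Let $H$ be a graph on $[N]$ in which every edge $xy$ with $x<y$ has a label $\theta(x,y)\in[0,M]$. Then there exist $\m{z}_1,\dots,\m{z}_N\in Z^T$ such that the spanning subgraph $H'$ formed by the edges $xy$ with $x<y$ and $\m{z}_y\in\Omega(\m{z}_x,\theta(x,y))$ satisfies
$$\alpha(H')\leq 2TM^{14}\alpha(H).$$
\end{theorem}

We derive the transference theorem from it first.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $G$ have vertex set $[N]$, and let $A_1,\dots,A_h$ be the matrices defining it. Put $M=rk\lceil p^{1/k}\rceil$ and $T=4rk$. Then $M^{T/4}\geq 2p^r\geq 2N$. As $k\geq 8$ and $p$ is large, we also have
$$M\geq\max\{M_0,T\},\qquad L<p,\qquad 2TM^{14}\leq p^{15/k}.$$
For $j\in[h]$, let $\theta_j(x,y)=\langle X_j(x),Y_j(y)\rangle$ be given by Lemma \ref{lemma:digits} applied to $A_j$.

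Let $G_0=G$. For $j=1,\dots,h$, apply Theorem \ref{thm:guess} to $G_{j-1}$ with the labels $\theta_j$. This gives $\m{z}^j_1,\dots,\m{z}^j_N\in Z^T$ and a spanning subgraph $G_j$ of $G_{j-1}$. The graph $G'=G_h$ satisfies $\alpha(G')\leq p^{15h/k}\alpha(G)$. It remains to check that $G'$ is semialgebraic.

For $j\in[h]$ and $i\in[T]$, define functions $v_{ji},u_{ji},P_{ji}$ of $(x,y)\in[N]^2$ by
\begin{equation}\label{equ:P}
(v_{ji},u_{ji})=\m{z}^j_y(i)-\m{z}^j_x(i),\qquad P_{ji}=v_{ji}\,\theta_j(x,y)-u_{ji}.
\end{equation}
Fix $x<y$, and call $i$ a \emph{$j$-hit} if $v_{ji}\neq 0$ and $|P_{ji}|<1$. By construction, $xy$ is an edge of $G'$ exactly when it is an edge of $G$ and the number of $j$-hits is odd for every $j\in[h]$. We claim that
\begin{equation}\label{equ:read}
\text{if $i$ is a $j$-hit, then}\qquad A_j(x,y)=0\iff P_{ji}=0.
\end{equation}
Indeed, $pP_{ji}$ is an integer congruent to $v_{ji}A_j(x,y)$ modulo $p$, and $0<|v_{ji}|<L<p$. As $p$ is prime, $A_j(x,y)=0$ holds if and only if $P_{ji}$ is an integer. Since $|P_{ji}|<1$, this means $P_{ji}=0$.

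It follows that the signs of
\begin{equation}\label{equ:signs}
v_{ji},\quad P_{ji}-1,\quad P_{ji},\quad P_{ji}+1\qquad(j\in[h],\ i\in[T])
\end{equation}
determine whether $xy$ is an edge of $G'$. They tell us which indices are hits. If some $j$ has an even number of hits, then $xy$ is not an edge. Otherwise every $j$ has a hit, so (\ref{equ:read}) tells us which of the $A_j(x,y)$ vanish, and hence whether $xy$ is an edge of $G$.

Represent the vertex $x$ by the point whose coordinates are $x$ and the coordinates of $X_j(x)$, $Y_j(x)$ and $\m{z}^j_x$ for $j\in[h]$. The dimension is $1+h(2rk+2T)=1+10hrk$. The $4hT$ functions in (\ref{equ:signs}) are polynomials of degree at most 3 in the points representing $x$ and $y$. Add the same polynomials with $x$ and $y$ interchanged, and the polynomial $y-x$. The signs of these $1+32hrk$ polynomials determine adjacency in $G'$.
\end{proof}

We prove Theorem \ref{thm:guess} with the help of two lemmas. In both, $M$ is larger than a suitable absolute constant. The first one finds, in a dense subset of the grid, a point that sees the set in every direction.

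\begin{lemma}\label{lemma:center}
If $A\subset Z$ and $|A|\geq|Z|/M$, then there exists $z\in A$ such that $\tau(z,\theta)$ meets $A$ for every $\theta\in[0,M]$.
\end{lemma}

\begin{proof}
Suppose that each $z\in A$ has some $\theta_z\in[0,M]$ with $\tau(z,\theta_z)\cap A=\emptyset$. Let $\ell_z$ be the line of slope $\theta_z$ through $z$. Every other point $z+(v,u)$ of $A$ satisfies $|v\theta_z-u|\geq 1$. This holds by the choice of $\theta_z$ if $v\neq 0$, and because $u$ is a nonzero integer if $v=0$. So the distance of this point from $\ell_z$ is at least $(1+\theta_z^2)^{-1/2}\geq 1/(2M)$. Scale the plane by $1/L$ and apply Lemma \ref{lemma:CPZ}. As $|A|\geq M^{13}$, we get
$$\frac{1}{2M^8}\leq C_0|A|^{-5/8}\leq C_0M^{-65/8},$$
which is false for large $M$.
\end{proof}

The second lemma is a version for $Z^T$ in which the required density decays exponentially in $T$. Its proof starts by fixing some coordinates so that the remaining ones are well spread, a step familiar from communication complexity \cite{GLMWZ}.

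\begin{lemma}\label{lemma:product}
Let $T\leq M$, and let $A\subset Z^T$ satisfy $|A|>M^{-T/2}|Z|^T$. Then there exist $\m{w}\in A$ and $i\in[T]$ such that $\Omega(\m{z},\theta)$ meets $A$ for every $\theta\in[0,M]$ and every $\m{z}\in Z^T$ with $\m{z}(i)=\m{w}(i)$.
\end{lemma}

\begin{proof}
For $J\subset[T]$ and $\zeta\in Z^J$, let $A[J,\zeta]$ be the set of elements of $A$ that agree with $\zeta$ on $J$. Choose $J$ and $\zeta$ maximizing
$$|A[J,\zeta]|\cdot\big(|Z|/\sqrt M\big)^{|J|}.$$
By the assumption on $|A|$, the choice $J=\emptyset$ gives a larger value than any choice with $J=[T]$. So we can fix an index $i\notin J$. Let $\m{W}$ be a uniformly random element of $A'=A[J,\zeta]$. By maximality, for all distinct $j,j'\notin J$ and all $a,b\in Z$,
\begin{equation}\label{equ:spread}
\PP(\m{W}(j)=a)\leq\frac{\sqrt M}{|Z|}\qquad\text{and}\qquad\PP(\m{W}(j)=a,\ \m{W}(j')=b)\leq\frac{M}{|Z|^2}.
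\end{equation}
(The first inequality holds for every $j\notin J$, even if there is only one such index.)

Let $A_0$ be the set of $a\in Z$ with $\PP(\m{W}(i)=a)\geq 1/(2|Z|)$. Then $\PP(\m{W}(i)\in A_0)\geq 1/2$, so (\ref{equ:spread}) gives $|A_0|\geq|Z|/(2\sqrt M)\geq|Z|/M$. Let $c\in A_0$ be the point given by Lemma \ref{lemma:center}, and pick $\m{w}\in A'$ with $\m{w}(i)=c$. We show that $\m{w}$ and $i$ have the required property.

Take $\theta\in[0,M]$ and $\m{z}$ with $\m{z}(i)=c$, and write $\tau_j=\tau(\m{z}(j),\theta)$. Recall that $|\tau_j|/|Z|\leq 2/L$. By (\ref{equ:spread}),
$$\PP\big(\m{W}(j)\in\tau_j\text{ for some }j\notin J\big)\leq\frac{2T\sqrt M}{L}<1.$$
Hence some $\m{w}'\in A'$ satisfies $\m{w}'(j)\notin\tau_j$ for all $j\notin J$. Next, by the choice of $c$, there exists $a\in\tau_i\cap A_0$. By (\ref{equ:spread}) and the definition of $A_0$,
$$\PP\big(\m{W}(j)\in\tau_j\text{ for some }j\notin J\cup\{i\}\ \big|\ \m{W}(i)=a\big)\leq\frac{4TM}{L}<1.$$
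Hence some $\m{w}''\in A'$ satisfies $\m{w}''(i)\in\tau_i$, and $\m{w}''(j)\notin\tau_j$ for all other $j\notin J$. Since $\m{w}'$ and $\m{w}''$ agree on $J$, the number of indices $j$ with $\m{w}''(j)\in\tau_j$ is exactly one more than the corresponding number for $\m{w}'$. So one of $\m{w}',\m{w}''$ lies in $\Omega(\m{z},\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:guess}]
Choose $\m{z}_1,\dots,\m{z}_N\in Z^T$ independently and uniformly at random. Let $K=2T|Z|\alpha(H)=2TM^{14}\alpha(H)$. There are fewer than $N^K$ sets $S\subset[N]$ of size $K$, so it suffices to show that each of them is independent in $H'$ with probability at most $N^{-K}$.

Fix such a set $S$. For $y\in S$, let $\Gamma(y)$ be the set of $x\in S$ with $x<y$ and $xy\in E(H)$. Let $A_y$ be the set of all $\m{w}\in Z^T$ such that
\begin{description}
\item[(a)] $\m{w}\notin\Omega(\m{z}_x,\theta(x,y))$ for every $x\in\Gamma(y)$, and
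\item[(b)] for every $i\in[T]$ there exists $x\in\Gamma(y)$ with $\m{z}_x(i)=\m{w}(i)$.
\end{description}
The set $A_y$ is determined by the $\m{z}_x$ with $x<y$. Moreover, we always have
\begin{equation}\label{equ:small}
|A_y|\leq M^{-T/2}|Z|^T.
\end{equation}
Otherwise, take $\m{w}\in A_y$ and $i$ from Lemma \ref{lemma:product}. By (b), some $x\in\Gamma(y)$ has $\m{z}_x(i)=\m{w}(i)$. Then $\Omega(\m{z}_x,\theta(x,y))$ meets $A_y$, contrary to (a).

Suppose now that $S$ is independent in $H'$. Then $\m{w}=\m{z}_y$ satisfies (a) for every $y\in S$. If it violates (b), then for some $i\in[T]$ and $a\in Z$, the vertex $y$ belongs to
$$S_{i,a}=\{y\in S:\ \m{z}_y(i)=a,\text{ and }\m{z}_x(i)\neq a\text{ for all }x\in\Gamma(y)\}.$$
Each $S_{i,a}$ is an independent set of $H$, so these sets cover at most $T|Z|\alpha(H)=K/2$ vertices. Therefore, $\m{z}_y\in A_y$ for at least $K/2$ vertices $y\in S$.

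Reveal $\m{z}_1,\dots,\m{z}_N$ in this order. By (\ref{equ:small}), the probability that $\m{z}_y\in A_y$ for all $y$ in a given set of $K/2$ vertices is at most $M^{-TK/4}$. Thus $S$ is independent in $H'$ with probability at most $2^KM^{-TK/4}\leq N^{-K}$.
\end{proof}

\section{Independent sets in fixed dimension}\label{sect:upper}

Here we prove Theorem \ref{thm:upper}, by a recursion in the spirit of \cite{APPRS}. Call a pair $(U,U')$ of vertex sets \emph{homogeneous} if either all or none of the pairs of distinct vertices $x\in U$, $y\in U'$ are edges. We allow $U=U'$. The following is the graph case of the regularity lemma of Tidor and Yu.

\begin{lemma}[\cite{TY}]\label{lemma:TY}
For all $d,t$ there exists $C_1\geq 1$ such that the following holds for every $\eta\in(0,1)$. The vertex set of an $N$-vertex semialgebraic graph of dimension $d$ and complexity $t$ can be partitioned into at most $C_1\eta^{-d}$ parts $V_i$ so that $\sum|V_i||V_j|\leq\eta N^2$, where the sum is over all ordered pairs $(i,j)$, including $i=j$, for which $(V_i,V_j)$ is not homogeneous.
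\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
As $\gamma<1/d$, we can fix $\eta\in(0,1)$ such that $K=C_1\eta^{-d}$ satisfies $1/(4\eta)\geq(2K)^\gamma$. Let $c_2=1$ and $c_s=c_{s-1}/(2Ks)$ for $s\geq 3$. We prove $\alpha(G)\geq c_sN^\gamma$ by induction on $s$, and for fixed $s$ by induction on $N$. The cases $s=2$ and $N=1$ are clear.

Take the partition given by Lemma \ref{lemma:TY}, and call a part \emph{large} if it has at least $N/(2K)$ vertices. The union $U$ of the large parts has size at least $N/2$. If some large part is a clique or an independent set, then $\alpha(G)\geq N/(2Ks)$, since cliques have fewer than $s$ vertices. So assume that $(V_i,V_i)$ is not homogeneous for any large part $V_i$.

Form an auxiliary graph on $U$ by joining two vertices if the pair of parts containing them is not homogeneous. If it has $e$ edges, then $2e+|U|\leq\eta N^2$. By Tur\'an's theorem, it has an independent set of size at least $|U|^2/(2e+|U|)\geq 1/(4\eta)$. This gives at least $1/(4\eta)>1$ distinct large parts, any two of which form a homogeneous pair.

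If two of these parts are completely joined, then both are $K_{s-1}$-free, and $\alpha(G)\geq c_{s-1}(N/2K)^\gamma\geq c_sN^\gamma$. Otherwise, there are no edges between them, and induction on $N$ gives
$$\alpha(G)\geq\frac{1}{4\eta}\,c_s\left(\frac{N}{2K}\right)^{\gamma}\geq c_sN^\gamma.\qedhere$$
\end{proof}

\section{Constructions}\label{sect:construction}

We apply Theorem \ref{thm:transfer} to the Ramsey graphs of Brada\v{c} \cite{B26}. The next lemma, including the counting argument in its proof, comes from that work. Earlier Ramsey graphs on incident pairs appear in \cite{CPR,AP01}, and the method of counting independent sets and then sampling goes back to \cite{AR05,MuV}. We give a full proof because we need the algebraic form of the graphs.

\begin{lemma}[\cite{B26}]\label{lemma:bradac}
For every $s\geq 3$ and every sufficiently large prime $p$, there are vectors $a_x,b_x\in\F_p^s$ for $x\in[p^{s-1}]$ with the following property. The graph $G$ in which $x<y$ are adjacent if and only if
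$$\langle a_x,b_y\rangle=0\qquad\text{and}\qquad\langle a_y,b_x\rangle\neq 0$$
is $K_s$-free and satisfies $\alpha(G)\leq p(\log p)^2$.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ consist of one nonzero vector from each one-dimensional subspace of $\F_p^s$. A subspace of dimension $j$ contains at most $2p^{j-1}$ elements of $\mathcal{P}$. A \emph{flag} is a pair $(a,b)\in\mathcal{P}^2$ with $a\perp b$, that is, $\langle a,b\rangle=0$. There are at least $p^{2s-3}$ flags. Let the $(a_x,b_x)$ be independent, uniformly random flags.

The graph $G$ is always $K_s$-free. Indeed, suppose that $x_1<\dots<x_s$ form a clique. For $j<s$, the vector $b_{x_j}$ is orthogonal to $a_{x_1},\dots,a_{x_j}$ but not to $a_{x_{j+1}}$. So $a_{x_1},\dots,a_{x_s}$ is a basis of $\F_p^s$. But the nonzero vector $b_{x_s}$ is orthogonal to all of its members, which is impossible.

For $X,Y\subset\mathcal{P}$, let $e(X,Y)$ be the number of flags in $X\times Y$. The 0-1 matrix of the relation $\perp$ on $\mathcal{P}$ is symmetric and has constant row sums. Its density $\rho$ lies in $[1/(2p),1/p]$, and its square is $p^{s-2}I$ plus a multiple of the all-ones matrix. The expander mixing lemma therefore gives
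\begin{equation}\label{equ:mix}
\big|e(X,Y)-\rho|X||Y|\big|\leq\sqrt{p^{s-2}|X||Y|}.
\end{equation}

Call a sequence of flags $(a^i,b^i)$ \emph{free} if $a^i\perp b^j$ implies $a^j\perp b^i$ whenever $i<j$. A set of vertices is independent exactly when its flags, listed in order, form a free sequence. Given a free sequence, define for $y\in\mathcal{P}$ and $0\leq j\leq s-1$
$$W(y)=\operatorname{span}\{b^i:a^i\perp y\},\qquad Y_j=\{y\in\mathcal{P}:\dim W(y)=j\}.$$
For each $j$, fix an index $j^*\leq j$ for which $|Y_{j^*}|$ is largest. An \emph{extension} is a flag $(a,b)$ that can be appended to the sequence so that it stays free. An extension satisfies $a\perp W(b)$, and so $b\in Y_j$ for some $j\leq s-1$. Call the extension \emph{productive} if at least $|Y_{j^*}|/(8p)$ elements $y\in Y_{j^*}$ satisfy $a\perp y$ and $b\notin W(y)$.

We claim that there are at most $52sp^{s-1}$ unproductive extensions. Fix $j$ with $Y_j\neq\emptyset$, and write $Y=Y_{j^*}$. An unproductive extension $(a,b)$ with $b\in Y_j$ falls in one of two cases.

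\textbf{Case 1.} $a$ is orthogonal to at most $|Y|/(4p)$ elements of $Y$. Let $X$ be the set of all $a\in\mathcal{P}$ with this property. By (\ref{equ:mix}), we have $|X||Y|/(4p)\leq\sqrt{p^{s-2}|X||Y|}$, so $|X||Y_j|\leq|X||Y|\leq 16p^s$. Using (\ref{equ:mix}) again, the number of extensions in this case is at most $e(X,Y_j)\leq 20p^{s-1}$.

\textbf{Case 2.} $b\in W(y)$ for at least $|Y|/(8p)$ elements $y\in Y$. For $y\in Y$, the space $W(y)$ contains at most $2p^{j-1}$ elements of $\mathcal{P}$, so there are at most $16p^j$ choices of $b$. Given $b\in Y_j$, there are at most $2p^{s-j-1}$ choices of $a\perp W(b)$. This case contributes at most $32p^{s-1}$ extensions.

Summing over $j$ proves the claim. Next, build a free sequence one flag at a time, and consider the sets $U_j=Y_0\cup\dots\cup Y_j$. These sets never grow. A productive step with $b\in Y_j$ removes at least $|Y_{j^*}|/(8p)\geq|U_{j^*}|/(8sp)$ elements from the nonempty set $U_{j^*}$. Hence, the number of productive steps is at most some integer $w=O_s(p\log p)$.

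Let $n=\lceil p(\log p)^2\rceil$. Given any free sequence, a random flag is an unproductive extension of it with probability at most $52sp^{2-s}$. So a sequence of $n$ independent random flags is free with probability at most
$$2^n(52sp^{2-s})^{n-w}\leq(C_2p^{2-s})^n$$
for some $C_2=C_2(s)$, where we used that $p^{sw}=e^{O_s(n)}$. The expected number of independent sets of size $n$ in $G$ is therefore at most
$$\binom{p^{s-1}}{n}(C_2p^{2-s})^n\leq\left(\frac{eC_2p}{n}\right)^n<1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
We show that $C=2000$ works. Assume first that $d\geq 200s$, and let
$$k=\left\lfloor\frac{d-1}{20s}\right\rfloor\geq\frac{d}{20s}-1\geq\frac{9d}{200s}\geq 9.$$
Choose a prime $p$ with $N^{1/(s-1)}\leq p\leq 2N^{1/(s-1)}$, and restrict the graph of Lemma \ref{lemma:bradac} to its first $N$ vertices. The result is $(p,s,2)$-modular, with $A_1(x,y)=\langle a_x,b_y\rangle$ and $A_2(x,y)=\langle a_y,b_x\rangle$. Theorem \ref{thm:transfer} gives a spanning subgraph $G'$, which is $K_s$-free and semialgebraic of dimension $1+20sk\leq d$ and complexity $1+64sk\leq 4d$. We can add zero coordinates to make the dimension exactly $d$. As $30/(k(s-1))\leq 1000/d$, for large $N$ we have
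$$\alpha(G')\leq p^{1+30/k}(\log p)^2\leq N^{\frac{1}{s-1}+\frac{1001}{d}}.$$

If $600\leq d<200s$, apply the previous case with $s'=\lfloor d/200\rfloor$ in place of $s$. Here $3\leq s'<s$ and $s'-1\geq d/600$, so we get a $K_s$-free graph with independence number at most $N^{1601/d}$. If $d<600$, the empty graph will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound holds for all graphs \cite{ESz35}. For the lower bound, assume $\eps<1$, and choose $d$ with $(s-1-\eps)(\frac{1}{s-1}+\frac Cd)<1$. For large $n$ and $N=\lceil n^{s-1-\eps}\rceil$, the graph of Theorem \ref{thm:dim} has no independent set of size $n$. So we can take $t=4d$.
\end{proof}

We turn to the geometric descriptions of these graphs. The way zero tests are absorbed into one inequality below is known from the study of sign-rank, see \cite{GHIS}.

\begin{proof}[Proof of Theorem \ref{thm:simplices}]
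Fix $d\geq\max\{200s,C/\eps\}$, and let $G$ be the graph constructed in the proof of Theorem \ref{thm:dim}. In this proof, \emph{bounded} means bounded in terms of $s$ and $\eps$, and matrices are multiplied entrywise. Sums and products of boundedly many matrices of bounded rank have bounded rank. In particular, the functions $v_{ji}$ and $P_{ji}$ from (\ref{equ:P}) are $N\times N$ matrices of bounded rank.

Two vertices $x<y$ are adjacent if and only if $A_1(x,y)=0$, $A_2(x,y)\neq 0$, and the numbers of 1-hits and of 2-hits are both odd. Note that $0<|P_{2i}|<1$ forces $v_{2i}\neq 0$. So by (\ref{equ:read}), adjacency is equivalent to the following two conditions.
\begin{description}
\item[(1)] The number of $i\in[T]$ with $v_{1i}\neq 0$ and $P_{1i}=0$ is odd.
\item[(2)] The number of $i\in[T]$ with $0<|P_{2i}|<1$ is odd.
\end{description}
Say that a matrix is \emph{correct} on a set of pairs $x<y$ if it is positive on the edges and negative on the non-edges in this set. Divide the pairs into classes according to which of the $4T$ matrices $v_{1i}$, $P_{1i}$, $P_{2i}$, $P_{2i}^2-1$ vanish. The truth of (1) and the set $I=\{i:P_{2i}\notin\{-1,0,1\}\}$ are constant on each class. If (1) fails on a class, then the constant matrix $-1$ is correct on it. If (1) holds, then $-\prod_{i\in I}(P_{2i}^2-1)$ is correct on it.

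Suppose that $g_0$ is correct on a set of pairs where a matrix $f$ vanishes, and $g_1$ is correct on a set of pairs where $f$ is nowhere zero. Then $g_0+\lambda f^2g_1$ is correct on the union of the two sets if the number $\lambda$ is large enough. Merging the classes in this way, for one of the $4T$ matrices at a time, we obtain a matrix $F$ of bounded rank that is correct on all pairs $x<y$. For large $\lambda$, the symmetric matrix
$$Q(x,y)=\lambda^yF(x,y)+\lambda^xF(y,x)$$
has the same sign as $F(x,y)$ whenever $x<y$. Its rank is at most twice that of $F$, which proves (i).

For (ii), write $Q(x,y)=\langle\m{c}_x,\m{q}_y\rangle$ with $\m{c}_x,\m{q}_y\in\R^m$ and $m$ bounded. By adding a coordinate, we may assume that the points $\m{q}_y$ are distinct. The open half-space $\{\m{q}:\langle\m{c}_x,\m{q}\rangle>0\}$ contains $\m{q}_y$ for every neighbor $y$ of $x$. Choose a simplex $\Sigma_x$ in this half-space that contains all these points. Then for $y\neq x$, we have $\m{q}_y\in\Sigma_x$ if and only if $xy$ is an edge.

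To $\m{q}\in\R^m$ assign the linear form $\ell_{\m{q}}=\xi_0+\sum_{i=1}^m\m{q}(i)\xi_i$ in the variables $\xi_0,\dots,\xi_m$. The map $\m{q}\mapsto\ell_{\m{q}_x}\ell_{\m{q}}$ is an injective affine map into the space of quadratic forms, whose dimension is $\binom{m+2}{2}$. Let the simplex $\Delta_x$ be the image of $\Sigma_x$. For $x\neq y$, unique factorization shows that $\ell_{\m{q}_x}\ell_{\m{q}}=\ell_{\m{q}_y}\ell_{\m{q}'}$ holds exactly when $\m{q}=\m{q}_y$ and $\m{q}'=\m{q}_x$. Therefore, $\Delta_x$ meets $\Delta_y$ if and only if $xy$ is an edge. The simplices are compact, so they can also be enlarged slightly to full-dimensional simplices without creating new intersections.
\end{proof}

For the hypergraph result, we use the semialgebraic stepping-up construction from Section 2 of \cite{JT}. Here $\omega$ denotes the clique number.

\begin{lemma}[\cite{JT}]\label{lemma:stepup}
For every $t$ there exists $t'$ such that the following holds. If $G$ is a semialgebraic graph of complexity $t$ on $N$ vertices, then there is a 3-uniform semialgebraic hypergraph $\mathcal{H}$ of complexity $t'$ on $2^N$ vertices with $\omega(\mathcal{H})\leq\omega(G)+1$ and $\alpha(\mathcal{H})\leq N^{\alpha(G)}+1$.
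\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
Assume $\eps<1$, choose $d$ with $(s-2-\eps)(\frac{1}{s-2}+\frac Cd)<1$, and let $N=\lceil(\log n)^{s-2-\eps}\rceil$. Theorem \ref{thm:dim} gives a $K_{s-1}$-free graph $G$ of complexity $4d$ on $N$ vertices with $\alpha(G)\log N=o(\log n)$. The hypergraph given by Lemma \ref{lemma:stepup} has $2^N$ vertices, no clique of size $s$, and, for large $n$, no independent set of size $n$.
\end{proof}

\section{Concluding remarks}

We showed that $s-1$ is the smallest exponent that bounds the asymmetric Ramsey numbers of all semialgebraic graphs. The complexity of our graphs grows as the exponent approaches $s-1$, and we do not know whether this is necessary.

\begin{itemize}
\item Is there a single $t$ with $S_t(3,n)=n^{2-o(1)}$, or does every $t$ admit some $\delta>0$ with $S_t(3,n)=O(n^{2-\delta})$?
\item If $s$ is large compared to the dimension $d$, then Theorems \ref{thm:dim} and \ref{thm:upper} place the best exponent between $\Omega(d)$ and $d$. What is its exact value?
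\end{itemize}

The proof of Theorem \ref{thm:transfer} needs the characteristic to exceed the side length of the grid $Z$.

\begin{itemize}
\item Does a similar transference theorem hold for graphs defined over large fields of characteristic 2?
\end{itemize}

\end{document}
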